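# Polynomial growth of Sobolev norms for the defocusing cubic Schrödinger equation with harmonic trapping

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the defocusing cubic Schrödinger equation on $\mathbb R^3$ with a harmonic potential in two directions. For a dense set of smooth data, the $H^s$ norm is at least $t^{cs-1}$ at all large times. For every $s>1$, a generic solution is unbounded in $H^s$. We also prove arbitrarily large growth in polynomial time for the fully trapped equation on $\mathbb R^2$, and generic unbounded growth for the continuous resonant equation.

## 1. Introduction

Let $x\in\mathbb R^2$, $y\in\mathbb R$ and $H=-\Delta_x+|x|^2$. We consider
$$i\partial_tu=(H-\partial_y^2)u+|u|^2u\quad\text{on }\mathbb R^3,\tag{1}$$
$$i\partial_tu=Hu+|u|^2u\quad\text{on }\mathbb R^2.\tag{2}$$
Both have as resonant system the continuous resonant equation [FGH, GHT]
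$$i\partial_tg=\mathcal T(g):=\mathcal T(g,g,g).\tag{CR}$$
Here $\mathcal T$ is the mean of the $\pi$-periodic family
$$\mathcal N_\sigma(f,g,h)=2\pi e^{i\sigma H}\big(e^{-i\sigma H}f\;\overline{e^{-i\sigma H}g}\;e^{-i\sigma H}h\big).$$
Let $\mathcal H^s$ and $\Sigma^s$ be the domains of $H^{s/2}$ and $(H-\partial_y^2)^{s/2}$, and let $\Sigma^\infty=\bigcap_s\Sigma^s$. Their norms are equivalent to $\|u\|_{H^s}+\||x|^su\|_{L^2}$, where $H^s$ is the ordinary Sobolev space.

### Known results

With one trapped direction in $\mathbb R^3$, Cheng, Guo, Guo, Liao and Shen [CGGLS] proved that every finite-energy solution scatters. They point to weak turbulence under harmonic trapping as an open problem, and to the lack of a usable expression for the resonant nonlinearity as a main obstacle.

For (1), Hani and Thomann [HT] proved modified scattering to (CR) for small localized data. They asked whether Sobolev norms can grow for (CR), noting that this would give unbounded orbits for (1) and arbitrarily large growth for (2). With harmonic trapping, growth has been obtained by adding time-dependent potentials [FR, Cb], and for coupled lowest Landau level equations [ST]. Polynomial upper bounds for (2) are proved in [PTV].

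More is known in periodic geometry. On $\mathbb T^2$, arbitrarily large finite growth is due to [CKSTT], with time estimates in [GK]. Unbounded orbits on $\mathbb R\times\mathbb T^2$ were found in [HPTV]. Recently Chen [Ch] constructed, for each $s>1$, a datum in $H^s(\mathbb T^2)$ whose $H^s$ norm tends to infinity. For $s>2$ that paper obtains the rate $\log\|u(t)\|_{H^s}\asymp\sqrt{\log t/\log\log t}$.

These unbounded orbits are constructed at finite regularity, and their lower bounds are slower than every power of $t$. Bourgain conjectured an $O(t^\varepsilon)$ upper bound on the torus; see [Ch].

### New results

"Generic" means belonging to a dense $G_\delta$ set.

**Theorem 1.** There is an absolute constant $c>0$ with the following properties.

(a) For a dense set of data in $\Sigma^\infty$, there is $t_0$ such that the solution of (1) satisfies
$$\|u(t)\|_{H^s(\mathbb R^3)}\ge t^{cs-1}\qquad\text{for all }t\ge t_0\text{ and all }s\ge0.$$

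(b) For generic data in $\Sigma^\infty$, this inequality holds along a sequence $t_n\to\infty$.

**Theorem 2.** For every real $s>1$ and generic data in $\Sigma^s$, the solution of (1) satisfies $\limsup_{t\to\infty}\|u(t)\|_{H^s}=\infty$.

**Theorem 3.** For every real $s>1$ there are $C_s,c_s>0$ with the following properties.

(a) For every large $K$, each of the equations (2) and (CR) has a solution with radial Schwartz datum such that
$$\|u(0)\|_{\mathcal H^s}\le K^{-1},\qquad \|u(t)\|_{H^s}\ge K\quad\text{for some }t\in[K,K^{C_s}].$$

(b) For generic data in $H^s(\mathbb R^2)$, the solution of (CR) satisfies $\limsup_{t\to\infty}t^{-c_s}\|g(t)\|_{H^s}=\infty$.

The range $s>1$ is optimal, by the conservation laws. To my knowledge, Theorem 1 is the first power lower bound for an autonomous defocusing cubic Schrödinger equation. It shows that the analogue of Bourgain's conjecture fails for (1).

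Theorems 1 and 2 impose no weight in $y$. Corollary 11 gives unbounded orbits in the modified scattering regime as well. I do not construct a single unbounded orbit of (2), or of (CR) in the weighted space $\mathcal H^s$.

### Method

A Gaussian condensate slowly rotates a high-frequency radial wave in phase space. If the Gaussian is dilated, the rotation follows an ellipse and changes the energy of the wave. Section 3 uses one strongly dilated Gaussian. To reach all $s>1$, we must track its recoil. Section 4 sends a weak wave along the $y$-axis through a train of $k$ Gaussians of alternating widths, which multiplies its energy by about $3^k$.

The use of Baire's theorem follows Hani [Ha] and Gérard–Grellier [GG]. Modulation along the symmetry group of the oscillator appears in [FR, Cb].

## 2. Preliminaries

Unlabelled norms are $L^2$ norms, and inner products are linear in the first slot. Put $P_R=\mathbf 1_{|\nabla_x|\ge R}$. Then $\|f\|_{H^s}\ge R^s\|P_Rf\|$, and
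$$\|\nabla_xf\|^2\le R^2\|f\|^2+\|\Delta_xf\|\,\|P_Rf\|.\tag{3}$$

We use the following standard facts.

* Equations (1) and (2) are globally well posed in the energy space and propagate higher regularity. On bounded time intervals, the $\Sigma^s$ or $\mathcal H^s$ norm is bounded in terms of that of the datum. This follows from local Strichartz estimates and energy conservation; see [Ca].
* By [FGH, GHT], $\mathcal T$ is bounded on $L^2$. Equation (CR) is globally well posed in $L^2$, $H^s$ and $\mathcal H^s$, and conserves $\|g\|^2$ and $\langle\mathcal T(g),g\rangle$.
* By [GHT, §2], $\mathcal T$ commutes with translations and with the group $\mathcal G$ generated by $e^{i\tau\Delta}$ and $e^{i\tau|x|^2}$. This group is a representation of $SL_2(\mathbb R)$ and contains the dilations $S_\lambda f=\lambda f(\lambda\,\cdot)$. Moreover,
$$H\mathcal T(f,g,h)=\mathcal T(Hf,g,h)-\mathcal T(f,Hg,h)+\mathcal T(f,g,Hh).\tag{4}$$

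Let $Z=H^1(\mathbb R_y;\mathcal H^2_{\rm rad})$. Since $\mathcal H^2$ is an algebra, the maps $\mathcal N_\sigma$, $\mathcal T$ and
$$\widetilde{\mathcal N}_\sigma=\int_0^\sigma(\mathcal N_{\sigma'}-\mathcal T)\,d\sigma'$$
are bounded on $\mathcal H^2$ and on $Z$, uniformly in $\sigma$.

### Radial functions

In the rest of this section and in Sections 3 and 4, all functions are radial in $x$. The Laguerre functions $h_n=\pi^{-1/2}L_n(|x|^2)e^{-|x|^2/2}$ form an orthonormal basis, with $Hh_n=(4n+2)h_n$.

Identify $f=\sum f_nh_n$ with $\sum f_ne^{in\theta}\in L^2(\mathbb T,d\theta/2\pi)$, and write $\|f\|_\infty$ for the supremum on $\mathbb T$. Set
$$D=-i\partial_\theta,\qquad J_+=e^{i\theta}(D+1),\qquad J_-=e^{-i\theta}D=J_+^*.$$
The Laguerre recurrence gives
$$|x|^2=\tfrac12H-J_+-J_-,\qquad -\Delta_x=\tfrac12H+J_++J_-=2(1+\cos\theta)D+1+e^{i\theta}.\tag{5}$$
The self-adjoint generators of $\mathcal G$ are spanned by $H$ and the operators $\zeta J_++\bar\zeta J_-$, $\zeta\in\mathbb C$.

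Let $\beta_n=4^{-n}\binom{2n}n$. This sequence decreases, starts with $1,\frac12,\frac38$, and is asymptotic to $(\pi n)^{-1/2}$. Write $\beta$ for the corresponding multiplier, and define the matrix
$$(\Gamma_f)_{jk}=\sqrt{\beta_j\beta_k}\,f_{j+k}.$$
Since $\sum_{j+k=n}\beta_j\beta_k=1$, its Hilbert–Schmidt norm is $\|f\|$.

The next formula is a radial form of the representation of the Strichartz norm in [HZ]. It recalls the Hankel structure of the Szegő equation [GG].

**Lemma 4.** $\langle\mathcal T(f,g,h),k\rangle=\operatorname{Tr}(\Gamma_f\Gamma_g^*\Gamma_h\Gamma_k^*)$.

*Proof.* Let
$$G_z=\sum z^nh_n=\pi^{-1/2}(1-z)^{-1}\exp\Big(-\frac{|x|^2}2\,\frac{1+z}{1-z}\Big).$$
If $e_j$ are the elementary symmetric functions of $z_1,\dots,z_4$, a Gaussian integral gives
$$2\pi\int G_{z_1}G_{z_2}G_{z_3}G_{z_4}\,dx=\big(1-e_4-\tfrac12(e_1-e_3)\big)^{-1}.$$
Take the $z_j$ real and small. Multiply $z_1,z_3$ by $e^{i\phi}$ and $z_2,z_4$ by $e^{-i\phi}$, and average in $\phi$. This yields
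$$\langle\mathcal T(G_{z_1},G_{z_2},G_{z_3}),G_{z_4}\rangle=\big((1-e_4)^2-pq\big)^{-1/2},$$
where $p=z_1+z_3-z_1z_3(z_2+z_4)$ and $q=z_2+z_4-z_2z_4(z_1+z_3)$. Expanding shows that
$$(1-e_4)^2-pq=(1-z_1z_2)(1-z_2z_3)(1-z_3z_4)(1-z_4z_1).$$
On the other hand, $\Gamma_{G_z}=v_zv_z^{\mathsf T}$ with $v_z=(\sqrt{\beta_j}z^j)_j$, and $v_z^{\mathsf T}v_w=(1-zw)^{-1/2}$. So the two sides agree on the $G_z$, whose span is dense. ∎

Taking products on $\mathbb T$, we obtain
$$\begin{gathered}\mathcal T(h_0,h_0,f)=\beta f,\qquad \mathcal T(h_0,f,h_0)=\bar f_0h_0,\\ \mathcal T(f,h_0,g)=\beta f\cdot\beta g,\qquad\langle\mathcal T(h_0,f,g),k\rangle=\langle g,\beta f\cdot\beta k\rangle.\end{gathered}\tag{6}$$
Let $\|f\|_*\le\|f\|$ be the Schatten $6$-norm of $\Gamma_f$. Then
$$\|\mathcal T(f,g,h)\|\le\|f\|_*\|g\|_*\|h\|_*,\qquad \|f\|_*\lesssim N^{-1/4}\|f\|_\infty\ \text{ if }f_n=0\text{ for }n<N/2.\tag{7}$$
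The first bound is Hölder's inequality for Schatten norms. For the second, the Hankel matrix $(f_{j+k})$ has operator norm at most $\|f\|_\infty$, and $\sum\beta_j^3<\infty$. Split $\Gamma_f$ into the rows $j\ge N/4$ and the remaining rows, on which $k\ge N/4$. In each part, one factor $\beta^{1/2}$ has operator norm $O(N^{-1/4})$ and the other has bounded Schatten $6$-norm.

## 3. Norm inflation for every $s>1$

Fix $s>1$ and $\alpha=\min\{\frac14,\frac{s-1}{2s+3}\}$. Constants in this section may depend on $s$.

**Proposition 5.** For every large integer $N$ there are a radial Schwartz function $g_0$ and numbers $R>0$ and $B\in[N^3,N^{4s}]$ with $\|g_0\|\le2$ and $\|g_0\|_{\mathcal H^s}\lesssim B$, such that the following holds. If $g:[0,N^{3/2}]\to L^2_{\rm rad}$ is continuous and piecewise $C^1$, and
$$g(0)=g_0,\qquad i\dot g=\mathcal T(g)+e,\qquad\|e(t)\|\le N^{-4},$$
then $R^s\|P_Rg(N^{3/2})\|\gtrsim N^{\alpha s}B$.

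Set
$$t_*=N^{3/2},\qquad\eta=N^{-\alpha},\qquad A=\eta N^{-1/2},\qquad m=A\eta^{1/2},\qquad d=\eta N^{-3/4}.$$
Note that $N^{-4}\le d^4=\eta^2d^2/t_*$ and $d+N^{-1}=o(m)$.

### 3.1. A high-frequency wave

**Lemma 6.** Let $t_1\le t_*$, and let $\zeta$ be piecewise continuous on $[0,t_1]$ with $|\zeta|\le\eta/t_*$. Put $X=\zeta J_++\bar\zeta J_-$. There is a function $b(t)$, with modes in $[0.9N,1.1N]$ and depending only on $\zeta|_{[0,t)}$, such that
$$\|b\|\sim m,\qquad\|b\|_\infty+N^{1/2}\|\beta b\|_\infty+N^{1/2}\|\dot b\|_\infty+N\|\beta\dot b\|_\infty\lesssim A,\tag{8}$$
$$e_b:=i\dot b-(2\beta+X)b\quad\text{satisfies}\quad\|e_b\|\lesssim\eta d/t_*,\tag{9}$$
$$\|b(0)\|_{\dot H^s(\mathbb R^2)}\lesssim\eta^sN^{s/2}m,\qquad\|\nabla_xb(t_*)\|^2\gtrsim Nm^2\ \text{ if }t_1=t_*.\tag{10}$$

*Proof.* Extend $\beta_n$ to real $n>0$ using the gamma function. Choose $F=F_N$, bounded in $C_c^\infty(\mathbb R)$, with $F(\rho)=2N^{1/2}\beta_{N\rho}$ on $[\frac12,\frac32]$. By Stirling's formula, $F'(1)\to-\pi^{-1/2}$.

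Put $\tau=t/t_*$ and $\nu=2t_*\operatorname{Re}(\zeta e^{i\theta})$. With primes on $\nu,\phi,p,V$ denoting $\partial_\theta$,
$$t_*X=\nu D+\tfrac12\nu-\tfrac i2\nu'.$$
Fix a nonzero $\chi\in C_c^\infty(-1,1)$ and solve
$$\phi_\tau+F(\phi')+\nu\phi'=0,\qquad\phi(0,\theta)=\theta,$$
$$p_\tau+Vp'+\tfrac12V'p+\tfrac i2\nu p=0,\qquad V=F'(\phi')+\nu,\qquad p(0,\theta)=\chi\Big(\frac{\theta-\pi}\eta\Big).$$

The characteristics solve $\theta_\tau=F'(\rho)+\nu$ and $\rho_\tau=-\nu'\rho$, with $\rho(0)=1$. They are $O(\eta)$-close to a rigid rotation in every $C^j$. So the solutions exist for $\tau\le t_1/t_*$, the function $\phi-\theta$ is periodic, and $\phi'=1+O(\eta)$ in every $C^j$. Also $|\partial_\theta^jp|\lesssim_j\eta^{-j}$, and $\|p\|$ is conserved. The support of $p$ lies in an interval of length $O(\eta)$ around $\pi-\tau\pi^{-1/2}+o(1)$.

Let $b$ be the projection of $Ape^{iN\phi}$ onto the modes in $[0.9N,1.1N]$. By nonstationary phase, the discarded part and its time derivative are $O(N^{-\infty})$ in every $C^j$.

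Write $F(D/N)f=\int\check F(\sigma)f(\theta+\sigma/N)\,d\sigma$. This operator is uniformly bounded on $L^\infty$, which gives (8). Taylor expansion gives
$$F(D/N)(pe^{iN\phi})=e^{iN\phi}\Big(F(\phi')p-\frac iNF'(\phi')p'-\frac i{2N}F''(\phi')\phi''p+O\big((N\eta)^{-2}\big)\Big).$$
Since $2t_*\beta b=NF(D/N)b$, the equations for $\phi$ and $p$ give $t_*\|e_b\|\lesssim AN^{-1}\eta^{-2}\le\eta d$. This is (9).

On the support of $p(0)$ we have $1+\cos\theta=O(\eta^2)$. So (5) gives $\|\Delta_x^jb(0)\|\lesssim_j(N\eta^2)^jm$, and interpolation gives the first part of (10). On the support of $p(1)$ we have $1+\cos\theta\gtrsim1$, and (5) gives the second part. ∎

### 3.2. Proof of Proposition 5

We first treat the datum $h_0+b(0)$, which does not depend on $\zeta$, and dilate at the end.

**Step 1: modulation.** Put $v=U(t)g$, where $U(t)\in\mathcal G$ solves $i\dot U=XU$ with $U(0)=1$. Mode by mode,
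$$i\dot v=\mathcal T(v)+Xv+Ue.$$
Choose $\zeta$ by
$$\zeta v_0+2\bar\zeta v_2=-(\mathcal T(v)+Ue)_1.\tag{11}$$
While $|v_0|>2|v_2|$, this defines an ODE on $SL_2(\mathbb R)$. It is smooth in $U$, because $(Uf)_n=\langle f,U^{-1}h_n\rangle$. Equation (11) forces $v_1\equiv0$. Thus
$$v=ah_0+w,\qquad w=b+r,$$
where $w$ and $r$ have only modes $n\ge2$, with $a(0)=1$ and $r(0)=0$.

We make the bootstrap assumptions
$$|\zeta|\le\eta/t_*,\qquad\|r\|\le d.\tag{12}$$
The quantities $\|v\|^2$ and $\langle\mathcal T(v),v\rangle$ vary by $O(t_*N^{-4})=O(\eta^2d^2)$. In particular, $|a|=1+o(1)$. By (7) and (8), $\|w\|_*\lesssim d$. By (6),
$$\mathcal T(v)=|a|^2ah_0+2|a|^2\beta w+Q+\mathcal T(w),\qquad Q=\bar a(\beta w)^2+2a\mathcal T(h_0,w,w),$$
with $\|Q\|\lesssim d^2$ and $\|\mathcal T(w)\|\lesssim d^3$. So (11) gives
$$|\zeta|\lesssim\|w\|_*^2+N^{-4}\lesssim\eta^2/t_*,$$
which improves the first assumption.

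**Step 2: conservation laws.** Since $\|\beta b\|\lesssim N^{-1/2}m$, we have $\langle\beta w,w\rangle=\langle\beta r,r\rangle+O(\eta d^2)$. Hence
$$\langle\mathcal T(v),v\rangle=|a|^4+4|a|^2\langle\beta w,w\rangle+O(d^3)=\big(|a|^2+2\langle\beta r,r\rangle\big)^2+O(\eta d^2).$$
Comparing with $t=0$ gives
$$|a|^2=1-2\langle\beta r,r\rangle+O(\eta d^2)=1+O(d^2).\tag{13}$$
Define $I=\|r\|^2-\|w\|^2=\|b\|^2-2\operatorname{Re}\langle w,b\rangle$. The near conservation of $|a|^2+\|w\|^2$, together with (13) and $2\beta_n\le\frac34$ for $n\ge2$, gives
$$\tfrac14\|r\|^2\le\langle(1-2\beta)r,r\rangle=I(t)-I(0)+O(\eta d^2).\tag{14}$$

**Step 3: the derivative of $I$.** Since $2\beta+X$ is symmetric,
$$\dot I=-2\operatorname{Im}\langle e_b,r\rangle-2\operatorname{Im}\big\langle Q+2(|a|^2-1)\beta w+\mathcal T(w)+Ue,\ b\big\rangle.$$
Here $\operatorname{Im}\langle\beta w,b\rangle=\operatorname{Im}\langle r,\beta b\rangle=O(d^2)$. Because $\langle\mathcal T(w),w\rangle$ is real, $\operatorname{Im}\langle\mathcal T(w),b\rangle=-\operatorname{Im}\langle\mathcal T(w),r\rangle=O(d^4)$. Therefore
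$$\dot I=-2\operatorname{Im}\langle Q,b\rangle+O(\eta d^2/t_*).$$

Put $\Lambda(f,g,h)=\int_{\mathbb T}\beta f\,\beta g\,\bar h$. By (6),
$$\operatorname{Im}\langle Q,b\rangle=\operatorname{Im}\big(\bar a\,[\Lambda(w,w,b)-2\Lambda(w,b,w)]\big).$$
Let $r_l$, $r_h$ and $r_m$ be the parts of $r$ with $n<N/3$, with $n\ge N/3$, and with $N/3\le n\le3N$. In $\Lambda$, the first two frequencies add up to the third. Hence
$$\begin{aligned}\Lambda(w,w,b)&=2\Lambda(r_l,b,b)+2\Lambda(r_l,r_m,b)+\Lambda(r_h,r_h,b),\\ \Lambda(w,b,w)&=\Lambda(r_l,b,b)+\Lambda(r_l+b,b,r_m)+\Lambda(r_h,b,r_h).\end{aligned}$$
The terms $\Lambda(r_l,b,b)$ cancel. By (8), the terms containing $r_h$ are $O(N^{-1}Ad^2)=O(\eta d^2/t_*)$.

**Step 4: the oscillating terms.** The remaining terms have the form $\int_{\mathbb T}q\Psi$, with
$$q\in\{\bar a\beta r_l,\ \bar a\beta b\},\qquad\Psi\in\{\beta r_m\cdot\bar b,\ \beta b\cdot\bar r_m\}.$$
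We have $i\dot a=a+O(d^2)$. On the modes $2\le n\le3N$, the equation for $r$ reads
$$i\dot r=2\beta r+O_{L^2}\big(|\zeta|Nd+d^2+\|e_b\|\big)=2\beta r+O_{L^2}(N^{-1/2}d).$$
With (8), this gives
$$\|q\|\lesssim d,\qquad i\dot q=(2\beta-1)q+O_{L^2}(N^{-1/2}d),\qquad\|\Psi\|\lesssim\frac{\eta d}N,\qquad\|\dot\Psi\|\lesssim\frac{\eta d}{t_*}.$$
Substitute $q=(1-2\beta)^{-1}\big(-i\dot q+O_{L^2}(N^{-1/2}d)\big)$ and integrate by parts in time:
$$\Big|\int_0^t\!\!\int_{\mathbb T}q\Psi\Big|\lesssim d\,\frac{\eta d}N+t_*\Big(d\,\frac{\eta d}{t_*}+N^{-1/2}d\,\frac{\eta d}N\Big)\lesssim\eta d^2.$$
So $I(t)-I(0)=O(\eta d^2)$, and (14) gives $\|r\|^2\lesssim\eta d^2$. This closes the bootstrap (12) on $[0,t_*]$.

**Step 5: conclusion.** Since $\int|\zeta|\le\eta$, the operator $U\Delta_xU^{-1}-\Delta_x$ is a combination of $H$ and $J_\pm$ with coefficients $O(\eta)$. So $f=U^{-1}b(t_*)$ satisfies
$$\|f\|\sim m,\qquad\|\nabla_xf\|^2\gtrsim Nm^2,\qquad\|\Delta_xf\|\lesssim Nm.$$
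By (3), $\|P_{R_0}f\|\gtrsim m$ when $R_0$ is a small fixed multiple of $N^{1/2}$. Also $\|P_{R_0}U^{-1}(ah_0+r)\|\lesssim N^{-1}+d=o(m)$. Hence
$$R_0^s\|P_{R_0}g(t_*)\|\gtrsim N^{s/2}m.$$

Now take $g_0=S_{N^3}(h_0+b(0))$, $R=N^3R_0$ and $B=N^{3s}\eta^sN^{s/2}m$. The hypothesis on $e$ is invariant under dilation. Our choice of $\alpha$ gives $\eta^sN^{s/2}m\ge1$, so $N^3\le B\le N^{4s}$. By (10), $\|g_0\|_{\dot H^s}\lesssim B$, while $\||x|^sg_0\|\lesssim1$. The lower bound becomes $\eta^{-s}B$. ∎

### 3.3. Proof of Theorem 3(a)

Choose $\varepsilon\sim B^{-1}N^{-\alpha s/2}$ with $t_*/\varepsilon^2\in\pi\mathbb N$. For (CR), use $\varepsilon g(\varepsilon^2t)$, where $g$ is the exact solution with datum $g_0$.

For (2), take $u(0)=\varepsilon\sqrt{2\pi}\,g_0$ and write $u(j\pi)=\varepsilon\sqrt{2\pi}\,V_j$. Mass conservation gives $\|V_j\|\le2$. Use $e^{-i\pi H}=1$, the $L^4_{t,x}$ Strichartz estimate on an interval of length $\pi$, and one Duhamel iteration. They give
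$$V_{j+1}=V_j-i\pi\varepsilon^2\mathcal T(V_j)+O_{L^2}(\varepsilon^4).$$
So the piecewise linear curve with $g(j\pi\varepsilon^2)=V_j$ solves (CR) with error $O(\varepsilon^2)=O(N^{-6})$. Proposition 5 applies to it.

In both cases the initial $\mathcal H^s$ norm is $O(N^{-\alpha s/2})$. Taking $N^{\alpha s/2}$ comparable to a large multiple of $K$, we obtain
$$\|u(0)\|_{\mathcal H^s}\le K^{-1},\qquad R^s\|P_Ru(t)\|\ge K\quad\text{at }t=t_*/\varepsilon^2\in[K,K^{C_s}].\tag{15}$$
This proves Theorem 3(a). ∎

### 3.4. Transfer to three dimensions

Let $g$ be a solution of (CR) satisfying (15) at a time $t_1$. Fix a real $\chi\in C_c^\infty(\mathbb R)$ equal to $1$ on $[0,1]$. With a new small parameter $\varepsilon$, write a solution of (1) as
$$u=\varepsilon\sqrt{2\pi}\,e^{-itH}V(\varepsilon^2t,x,\varepsilon^2y),\qquad V(0)=\chi(y)g(0,x).$$
Then $iV_t+\varepsilon^2V_{yy}=\mathcal N_{t/\varepsilon^2}(V)$.

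The function $W=\chi(y)g(\chi(y)^2t,x)$ is smooth in $(t,y)$ and solves $iW_t=\mathcal T(W)$. So $W-i\varepsilon^2\widetilde{\mathcal N}_{t/\varepsilon^2}(W)$ solves the equation for $V$ with error $O_Z(\varepsilon^2)$ on $[0,t_1]$. By Gronwall's inequality, $V(t_1)\to W(t_1)$ in $Z$ as $\varepsilon\to0$.

The change of variables multiplies $L^2$ norms by $\sqrt{2\pi}$. Take $\varepsilon$ small with $t_1/\varepsilon^2\in\pi\mathbb N$. We get a solution of (1) with Schwartz datum such that
$$\|u(0)\|_{\Sigma^s}\lesssim K^{-1},\qquad R^s\|P_Ru(t)\|\ge K\quad\text{for some }t\ge K.\tag{16}$$

## 4. Acceleration by a train of Gaussians

**Proposition 7.** There is $c>0$ such that, for every large $T$, equation (1) has a solution with
$$\|u(0)\|_{\Sigma^n}\le C_nT^{-1/5}\ \text{ for all }n,\qquad\|P_{(2T)^c}u(t)\|\ge T^{-1/2}\ \text{ for }T\le t\le2T.$$

Let $k$ be a large even integer. We write $a\lessapprox b$ if $a\le C^kb$ with $C$ absolute. We also use $L=C_*^k$, where the absolute constant $C_*$ is chosen last. No implicit constant depends on $L$.

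### 4.1. Linear acceleration

Let $S=S_4$, and let $\kappa_j\in\{0,1\}$ be the parity of $j$.

**Lemma 8.** There are times $0\le t_j\lessapprox1$, $1\le j\le k$, such that the functions
$$b_0=h_0,\qquad b_j=S^{\kappa_j}e^{-2it_j\beta}S^{-\kappa_j}b_{j-1}$$
satisfy $\|b_j\|_{\mathcal H^4}\lessapprox1$ and $\|P_{2^{k/2}}e^{-i\sigma H}b_k\|\gtrapprox1$ for all $\sigma\in\mathbb R$.

*Proof.* The $\mathcal H^4$ bound holds for any choice of times. Call a unit vector $f$ *balanced* if $|\langle J_+f,f\rangle|\le0.15\langle Hf,f\rangle$. This property is invariant under $e^{-i\sigma H}$. By (5), it implies
$$\min\big(\|\nabla_xf\|^2,\|xf\|^2\big)\ge\tfrac15\langle Hf,f\rangle,\qquad\langle HS^{\pm1}f,S^{\pm1}f\rangle\ge3\langle Hf,f\rangle.\tag{17}$$

We claim that for each unit $f\in\mathcal H^4$, the vector $e^{-2it\beta}f$ is balanced for some $0\le t\lesssim\|f\|_{\mathcal H^4}^4$. Indeed,
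$$\langle J_+e^{-2it\beta}f,e^{-2it\beta}f\rangle=\sum a_ne^{-2it\omega_n},\qquad a_n=(n+1)f_n\bar f_{n+1},\quad\omega_n=\frac{\beta_n}{2n+2}.$$
We have $\omega_n-\omega_{n+1}=3\omega_n/(2n+4)\gtrsim(n+1)^{-5/2}$. So the mean square of this sum over $[0,\tau]$ is at most
$$\sum|a_n|^2+\frac C\tau\Big(\sum(n+1)^{5/4}|a_n|\Big)^2\le\sum|a_n|^2+\frac{C'}\tau\|f\|_{\mathcal H^4}^4.$$
With $x_n=(n+\frac12)|f_n|^2$,
$$\sum|a_n|^2\le\frac43\sum x_nx_{n+1}\le\frac43\Big(\sum_{n\text{ even}}x_n\Big)\Big(\sum_{n\text{ odd}}x_n\Big)\le\frac{\langle Hf,f\rangle^2}{48}.$$
Since $\frac1{48}<0.15^2$ and $\langle Hf,f\rangle\ge2$, the claim follows.

The vector $h_0$ is balanced. Choose the $t_j$ successively so that each $S^{-\kappa_j}b_j$ is balanced. Then (17) gives $\|\nabla_xe^{-i\sigma H}b_k\|^2\ge3^k/5$. Now apply (3) with $R^2=2^k$. ∎

### 4.2. An approximate solution

We work for $0\le t\le2k+2$ with the dispersive resonant system
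$$iV_t+V_{yy}=\mathcal T(V).\tag{18}$$
Put $Y=y/L$. Fix a real $\rho_*\in C_c^\infty(0,1)$ with $\int\rho_*^2=1$. Define
$$\rho(Y)=\sum_{j=1}^k\sqrt{t_j}\,\rho_*(Y-j),\qquad E=e^{-it\rho(Y)^2}S^{\kappa(Y)}h_0,\qquad G=\rho E.$$
Here $S^\kappa=S_{4^\kappa}$. The function $\kappa:\mathbb R\to[0,1]$ is fixed, smooth and $2$-periodic, and equals $\kappa_j$ on the support of the $j$-th bump. By (6) and dilation covariance,
$$iG_t=\mathcal T(G),\qquad\mathcal T(G,G,r)=\rho^2S^\kappa\beta S^{-\kappa}r,\qquad\mathcal T(G,r,G)=\rho^2\,\overline{\langle r,E\rangle_x}\,E.\tag{19}$$

Let $\mathfrak b(Y)$ solve $i\mathfrak b'=2\rho^2S^\kappa\beta S^{-\kappa}\mathfrak b$, with $\mathfrak b=h_0$ for $Y\le1$. Then $\mathfrak b=b_k$ for $Y\ge k+1$. Set
$$B=\rho_*(Y-t)\,\mathfrak b(Y),\qquad B_1=-2L^{-2}\mathcal T(G,B,G),\qquad\Phi=\tfrac12Ly-\tfrac14L^2t,$$
$$W=G+L^{-3/2}\big(e^{i\Phi}B+e^{-i\Phi}B_1\big).$$
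The functions $E$, $G$, $B$, $L^2B_1$ and their $(t,Y)$-derivatives of order at most four are $\lessapprox1$ in $L^\infty_Y\mathcal H^2$. The last three functions are supported in $|Y|\lesssim k$.

We have $i(\partial_t+\partial_Y)B=2\mathcal T(G,G,B)$, and
$$\begin{aligned}(i\partial_t+\partial_y^2)(e^{i\Phi}B)&=e^{i\Phi}\big(i\partial_t+i\partial_Y+L^{-2}\partial_Y^2\big)B,\\(i\partial_t+\partial_y^2)(e^{-i\Phi}B_1)&=e^{-i\Phi}\big(-\tfrac12L^2+i\partial_t-i\partial_Y+L^{-2}\partial_Y^2\big)B_1.\end{aligned}$$
So the residual of $W$ in (18) consists of $L^{-2}G_{YY}$ and of terms with amplitude $\lessapprox L^{-3}$ and phases $e^{ij\Phi}$, $|j|\le3$. Integration in $y$ costs $L^{1/2}$, and differentiating a phase costs $L$. Therefore
$$\|iW_t+W_{yy}-\mathcal T(W)\|_Z\lessapprox L^{-3/2},\qquad\|W\|_Z\lessapprox L^{1/2},\qquad\|W-G\|_{W_y^{1,\infty}\mathcal H^2}\lessapprox L^{-1/2}.\tag{20}$$

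### 4.3. Stability with polynomial loss

Gronwall's inequality would lose a factor $\exp(C^k)$. The next lemma loses only $C^k$, which is what gives a power of $t$ in Theorem 1. Let $\mathcal Mr=2\mathcal T(G,G,r)+\mathcal T(G,r,G)$.

**Lemma 9.** Let $C_*$ be large, and suppose that $ir_t+r_{yy}=\mathcal Mr+f$ with $r(0)=0$. On any interval $[0,t']\subset[0,2k+2]$, we have $\sup\|r\|_Z\lessapprox\sup\|f\|_Z$.

*Proof.* First consider the scalar equation
$$iq_t+q_{yy}=\rho^2(q+\bar q).\tag{21}$$
It conserves $\int|q_y|^2+2\rho^2(\operatorname{Re}q)^2$, and $\big|\frac d{dt}\|q\|\big|\le2\sup|\rho|\,\|\rho\operatorname{Re}q\|$. So its flow has norm $\lessapprox1$ on $H^1$ for $|t|\le2k+2$. The flow preserves $\operatorname{Im}\int q_1\bar q_2$, so by duality the same bound holds on $H^{-1}$. By interpolation it holds on $L^2$.

Let
$$n_0=\sup\|r\|,\qquad n_1=\sup\|r\|_{H^1_yL^2_x},\qquad\delta=\sup\|f\|_{H_y^1L_x^2}.$$
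By (19), the function $q=\langle r,E\rangle_x$ solves (21) with the forcing
$$\langle f,E\rangle_x+2\langle r_y,E_y\rangle_x+\langle r,E_{yy}\rangle_x.$$
Hence $\sup\|q\|\lessapprox\delta+n_1/L$. The operator $\mathcal T(G,G,\cdot)$ is self-adjoint, so
$$\tfrac d{dt}\|r\|^2=2\operatorname{Im}\langle\rho^2\bar qE+f,r\rangle,\qquad\text{and thus}\qquad n_0\lessapprox\delta+n_1/L.$$

The operator $\mathcal M$ is symmetric for $\operatorname{Re}\langle\cdot,\cdot\rangle$, and both $\mathcal M$ and $\partial_t\mathcal M$ have norm $\lessapprox1$ on $L^2$. The energy identity gives
$$\Big|\frac d{dt}\big(\|r_y\|^2+\operatorname{Re}\langle\mathcal Mr,r\rangle\big)\Big|\lessapprox n_0^2+\delta n_1.$$
Thus $n_1\lessapprox n_0+\delta\lessapprox\delta+n_1/L$. For large $C_*$ we conclude that $n_1\lessapprox\delta$.

Finally, by (4), $iHr$ solves the same linear equation. Its forcing is $iHf$ plus terms trilinear in $HG$, $G$ and $r$. These terms are $\lessapprox n_1$ in $H^1_yL^2_x$. Applying the estimate just proved to $iHr$ gives the bound in $Z$. ∎

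By (20),
$$\|\mathcal T(W+r)-\mathcal T(W)-\mathcal Mr\|_Z\lessapprox L^{-1/2}\|r\|_Z+\|r\|_Z^2+\|r\|_Z^3.$$
For large $C_*$, Lemma 9 and a continuity argument give the following statement.

**(S)** If $V^\sharp(0)=W(0)$ and $V^\sharp$ solves (18) on $[0,t']\subset[0,2k+2]$ with error at most $L^{-3/2}$ in $Z$, then $\|V^\sharp-W\|_Z\lessapprox L^{-3/2}$ on that interval.

### 4.4. Proof of Proposition 7

Let $0<\varepsilon\le L^{-80}$ and write $u=\varepsilon\sqrt{2\pi}\,e^{-itH}V(\varepsilon^2t,x,\varepsilon y)$. Equation (1) becomes
$$iV_t+V_{yy}=\mathcal N_{t/\varepsilon^2}(V).\tag{22}$$
Time averaging fails at $y$-frequencies near $\varepsilon^{-1}$, so we arrange that these frequencies are exponentially small. Set
$$M=\exp(\varepsilon^{1/4}|\partial_y|),\qquad\Theta=\mathbf 1_{|\partial_y|\le\varepsilon^{-1/2}},\qquad V(0)=M^{-1}W(0).$$
With the same datum, first solve
$$i\widetilde V_t+\widetilde V_{yy}=\mathcal T(\widetilde V)+\Theta(\mathcal N_{t/\varepsilon^2}-\mathcal T)(\Theta\widetilde V).\tag{23}$$

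**Weighted estimates.** For any of our trilinear maps $\mathcal A$, put $\mathcal A^M(U)=M\mathcal A(M^{-1}U)$. On the Fourier side in $y$, this inserts the factor
$$\mu=\exp\big(\varepsilon^{1/4}(|\xi_1-\xi_2+\xi_3|-|\xi_1|-|\xi_2|-|\xi_3|)\big)\in(0,1].$$
As in [Te], $1-\mu\le(4\varepsilon^{1/4}\xi_{\rm med})^{1/4}$, where $\xi_{\rm med}$ is the median of the $|\xi_j|$. Also $\|\langle\xi\rangle^{1/4}\widehat U\|_{L^1_\xi\mathcal H^2}\lesssim\|U\|_Z$. Young's inequality shows that $\mathcal A^M$ is uniformly bounded on $Z$, and that
$$\|\mathcal T^M(U)-\mathcal T(U)\|_Z\lesssim\varepsilon^{1/16}\|U\|_Z^3.$$

Let $U=M\widetilde V$, so that $U(0)=W(0)$. Define
$$V^\sharp=U+i\varepsilon^2\,\Theta\,\widetilde{\mathcal N}^M_{t/\varepsilon^2}(\Theta U).$$
The correction vanishes at $t=0$, and its fast time derivative cancels the oscillating term in the equation for $U$.

As long as $\|U\|_Z\le L$, we have $\|\Theta U_t\|_Z\lesssim\varepsilon^{-1}L+L^3$. Also $\Theta\partial_y^2$ has norm at most $\varepsilon^{-1}$. So $V^\sharp$ solves (18) with error
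$$O_Z(\varepsilon^{1/16}L^3+\varepsilon L^5)=O_Z(L^{-2}).$$
By (S), $\|U-W\|_Z\lessapprox L^{-3/2}$. In particular $\|U\|_Z\lessapprox L^{1/2}$. By continuity, these bounds hold on all of $[0,2k+2]$.

**Removing the cutoff.** The operator $(1-\Theta)M^{-1}$ has norm at most $\exp(-\varepsilon^{-1/4})\le\exp(-L^{20})$. So $\widetilde V$ solves (22) with error $O_Z(L^3e^{-L^{20}})$. Gronwall's inequality costs only $e^{CkL^2}$, and gives $\|V-\widetilde V\|_Z\le L^{-2}$. Also $\|\widetilde V-U\|\lesssim\varepsilon^{1/4}\|U\|_Z$. We conclude that
$$\|V(t)-W(t)\|\lessapprox L^{-3/2}\qquad(0\le t\le2k+2).$$

**The lower bound.** Let $k+1\le t\le2k+2$. On the region $t<Y<t+1$ we have $W=L^{-3/2}e^{i\Phi}\rho_*(Y-t)b_k$. The operator $P_Re^{-i\sigma H}$ acts only in $x$. So Lemma 8 gives, for every $\sigma$ and large $C_*$,
$$\|P_{2^{k/2}}e^{-i\sigma H}V(t)\|\ge C^{-k}L^{-1}-C^kL^{-3/2}\ge L^{-2}.$$
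In the original variables,
$$\|P_{2^{k/2}}u(t)\|\ge\varepsilon^{1/2}L^{-2}\ge\varepsilon\qquad\text{for }k+1\le\varepsilon^2t\le2k+2.$$

**The datum.** We have
$$W(0)=\rho(Y)S^{\kappa(Y)}h_0+L^{-3/2}e^{iLy/2}\rho_*(Y)h_0.$$
Only the two $x$-profiles $h_0$ and $Sh_0$ occur. Since $\varepsilon L\le1$ and $M^{-1}$ is a contraction, $\|u(0)\|_{\Sigma^n}\le C_n\varepsilon^{1/2}L$ for every $n$.

Given a large $T$, let $k$ be the largest even integer with $C_*^{200k}\le T$, and put $\varepsilon=((k+1)/T)^{1/2}$. Then
$$T^{-1/2}\le\varepsilon\le L^{-80},\qquad\varepsilon^{1/2}L\le T^{-1/5},\qquad2^{k/2}\ge(2T)^c$$
for an absolute $c>0$. ∎

## 5. Superposition and the main theorems

Let $\tau_a$ denote translation by $a$, in $y$ for (1) and in $x_1$ for (CR).

**Lemma 10.** Let $u,v$ solve (1) with data in $\Sigma^\infty$, or (CR) with data in $L^2$. Let $u^a$ be the solution with datum $u(0)+\tau_av(0)$. For fixed $R$ and $T$, as $a\to\infty$,
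$$\|P_Ru^a(t)\|^2\to\|P_Ru(t)\|^2+\|P_Rv(t)\|^2\quad\text{uniformly on }[0,T].$$

*Proof.* We first show that $u^a-u-\tau_av\to0$ in $C([0,T];L^2)$.

For (1), all three solutions are bounded in $\Sigma^2\subset L^\infty$, uniformly in $a$. The cross terms in the nonlinearity of $u+\tau_av$ are $O(\|u\,\tau_av\|)$ in $L^2$. This tends to zero uniformly, because $u,v\in C([0,T];L^4)$. Gronwall's inequality in $L^2$ applies.

For (CR), the Strichartz estimate bounds the cross terms by
$$C\|e^{-i\sigma H}u\cdot e^{-i\sigma H}\tau_av\|_{L^2([0,\pi]\times\mathbb R^2)}.$$
This tends to zero, because $|e^{-i\sigma H}\tau_av|=\tau_{a\cos2\sigma}|e^{-i\sigma H}v|$. Gronwall's inequality applies again, since $\mathcal T$ is bounded on $L^2$.

Finally, $\langle P_Ru(t),\tau_aP_Rv(t)\rangle\to0$ uniformly, since both curves are compact in $L^2$. ∎

**Proof of Theorem 1.** Let $v_j$ be the solution from Proposition 7 with $T=2^j$. Fix $u_0\in\Sigma^\infty$ and a large $j_0$. We construct the datum
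$$u_0+\sum_{j\ge j_0}\tau_{a_j}v_j(0).$$
For any choice of the $a_j$, the series converges in $\Sigma^\infty$, and its sum tends to zero as $j_0\to\infty$.

Choose the $a_j$ successively. By Lemma 10, we can arrange that the solution for each partial sum satisfies
$$\min_{2^j\le t\le2^{j+1}}\|P_{2^{c(j+1)}}u(t)\|>\tfrac12\,2^{-j/2}$$
for every index $j$ already included. By continuous dependence, the solution for the full sum satisfies all these inequalities with $\ge$. Hence $\|P_{t^c}u(t)\|>t^{-1}$ for all $t\ge2^{j_0}$. This proves (a).

For each $n$, consider the set of data for which $\|P_{t^c}u(t)\|>t^{-1}$ at some time $t>n$. It is open in $\Sigma^\infty$, and we have just shown that it is dense. Baire's theorem gives (b). ∎

**Proof of Theorem 2.** Let $O_n\subset\Sigma^s$ be the set of data for which $R^s\|P_Ru(t)\|>n$ for some $R$ and some $t>n$. It is open. The space $\Sigma^\infty$ is dense in $\Sigma^s$, and $\tau_a$ is an isometry. So (16) and Lemma 10 show that $O_n$ is dense. Take $\bigcap_nO_n$. ∎

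**Proof of Theorem 3(b).** Put $c_s=1/(2C_s)$. In (15) we then have $K\ge K^{1/2}t^{c_s}$. Repeat the preceding proof in $H^s(\mathbb R^2)$ with the condition $R^s\|P_Rg(t)\|>nt^{c_s}$, using (15) in place of (16). ∎

The last result gives growth for solutions that decay at the linear rate.

**Corollary 11.** For each integer $n\ge8$, equation (1) has a solution $u\in C([0,\infty);\Sigma^n)$ with
$$\|u(t)\|_{L^\infty_y\mathcal H^1_x}\lesssim(1+t)^{-1/2},\qquad\limsup_{t\to\infty}\|u(t)\|_{\Sigma^n}=\infty.$$

*Proof.* We use the modified wave operator theorem of [HT]. Let $G(\tau)$ have partial Fourier transform $\widehat G(\tau,\cdot,\xi)$ solving (CR) for each $\xi$, and suppose that $G(0)$ is small in their Banach space $S^+$. The theorem gives a solution of (1) with the stated decay and with
$$\|u(t)-e^{-it(H-\partial_y^2)}G(\gamma\log t)\|_{\Sigma^n}\to0,$$
where $\gamma>0$ depends on normalizations. The $S^+$ norm adds only weights and derivatives in $y$ to the $\Sigma^n$ norm. So $\|\varphi(y)g(x)\|_{S^+}\le C_\varphi\|g\|_{\mathcal H^n}$ for Schwartz $\varphi$.

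Choose $\widehat\varphi_j\in C_c^\infty$ with disjoint supports, each equal to $1$ on a unit interval. For small $\delta>0$, Theorem 3(a) gives solutions $g_j$ of (CR) with
$$C_{\varphi_j}\|g_j(0)\|_{\mathcal H^n}\le2^{-j}\delta,\qquad\|g_j(\tau_j)\|_{H^n}\ge j,\qquad\tau_j\ge j.$$
Then $G(0)=\sum_j\varphi_j\,g_j(0)$ is small in $S^+$, and $\|G(\tau_j)\|_{\Sigma^n}\gtrsim j$. ∎
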